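\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\gog}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the central value of Rankin $L$-functions for conjugate self-dual representations of irregular weight over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
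\maketitle

\section*{Introduction}

\textbf{1.} A motive with coefficients in a number field has one $L$-function for each complex embedding of that field. Deligne's conjecture \cite{De} predicts that, at a critical point, these functions all vanish or none does. For algebraic cuspidal representations $\pi$, $\rho$ of linear groups \cite{Cl}, with the centre critical, the prediction reads
\begin{equation}\label{conj}
L(1/2,\pi\times\rho)=0\ \Leftrightarrow\ L(1/2,a(\pi)\times a(\rho))=0\qquad(a\in\Aut(\C)).
\end{equation}

Clozel and Kret \cite{CK} prove this for regular self-dual representations over a totally real field, under two hypotheses. The Archimedean weights of $\pi$ must differ by at least $2$ from each other, and by at least $3/2$ from those of $\rho$. They detect a non-zero central value by a residual class in Betti cohomology, and the hypotheses make the infinitesimal character of that class regular.

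The motives closest to the Birch and Swinnerton-Dyer conjecture are of the opposite kind. The weights of a symmetric power of a form of weight $2$ are consecutive. Those of an abelian surface, or of an Artin representation, are repeated, and then $\pi$ does not occur in Betti cohomology at all. We prove (\ref{conj}) over CM fields for the representations reached by the \emph{coherent} cohomology of unitary Shimura varieties. There is no condition on the two ranks, on the gaps between weights, or on the finite primes.

\vspace{2mm}
\noindent\textbf{2.} Let $E$ be a CM field. A conjugate self-dual cuspidal representation $\pi$ of $\GL(n,\A_E)$ is conjugate orthogonal or conjugate symplectic. Following \cite{FP}, we call $\pi$ \emph{weakly regular and odd} ($WRO$) if its parameter at each Archimedean prime is a sum of characters $(z/\bar z)^p$, none occurring more than twice, with $p\in\Z$ in the orthogonal case and $p\in\frac12+\Z$ in the symplectic case. Regular algebraic conjugate self-dual representations are $WRO$. We check in Proposition~\ref{exist} that $a(\pi)$ exists and is again cuspidal and $WRO$.

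\vspace{2mm}
\noindent\textbf{Theorem~\ref{main}.} \textit{Let $\pi$, $\rho$ be $WRO$ representations of $\GL(n,\A_E)$ and $\GL(m,\A_E)$, one conjugate orthogonal and the other conjugate symplectic. Then (\ref{conj}) holds for every $a\in\Aut(\C)$.}

\vspace{2mm}
The condition on the signs says exactly that $s=1/2$ is critical.

\vspace{2mm}
\noindent\textbf{3.} For examples, let $E$ be imaginary quadratic, with quadratic character $\eta$, and assume the base changes below are cuspidal. The symplectic factor can come from an odd symmetric power of a newform of weight $2$. It can also come from a Siegel eigenform of genus $2$, weight $2$ and trivial character, such as the form attached to a modular abelian surface; the weights are then $(\frac12,\frac12,-\frac12,-\frac12)$. The orthogonal factor can be an even symmetric power. It can also be $g_E\otimes\xi$, where $g$ is a newform of weight one, possibly icosahedral, and $\xi$ is a character of finite order whose restriction to $\A_\Q^\times$ is $\eta\omega_g^{-1}$; the weights are then $(0,0)$.

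In the setting of \cite{CK} the theorem removes both hypotheses on the weights, but only for the product $L(1/2,\pi\times\rho)L(1/2,\pi\times\rho\otimes\eta)$; see \S~4.4. We do not separate these two factors. Nor do we obtain a period formula, or the invariance of the order of vanishing conjectured by Gross.

\vspace{2mm}
\noindent\textbf{4.} Most earlier results concern regular weights. A sequel to \cite{CK} with Ta\"\i bi \cite{CKT} (quoted here from memory) extends the residual method to other base fields and to conjugate self-dual representations. When $3/2$ is also critical, one has the theorems of Harder and Raghuram \cite{HR}, \cite{Ra} on ratios of critical values. The closest work to ours is that of Grobner, Harris and Lin \cite{GHL} on Deligne's conjecture for regular conjugate self-dual representations; see \cite{Fac} for its recent continuation. We take two ideas from \cite{GHL} and from Harris \cite{Ha3}: enlarging a representation to an isobaric sum, and reading a Gan--Gross--Prasad period as a cup product in coherent cohomology.

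In irregular weight, the results we know of concern standard $L$-functions of holomorphic forms, or groups of small rank. The cup products used in small rank are those of \cite{HK} and \cite{LPSZ}.

\vspace{2mm}
\noindent\textbf{5.} Here is the proof in outline. Assume $L(1/2,\pi\times\tilde\rho)\ne0$. In Chapter~2 we enlarge $\pi$ and $\rho$ to sums $\Pi=\pi\boxplus\pi_1$ and $\Pi'=\rho\boxplus\rho_1$, keeping the central value non-zero, so that all weights but one become double. The auxiliary representations must then be irregular. The Burger--Sarnak method \cite{BS}, \cite{HL} does not produce such representations, because limits of discrete series are not isolated. We apply it over a cubic extension, where regular weights suffice, and return to $E$ by automorphic induction.

The rank of $\Pi'$ is now much larger than that of $\Pi$. We fill the difference with an Eisenstein series, whose period against a cusp form with base change $\Pi'$ is non-zero by the Gan--Gross--Prasad theorem for Bessel periods. In Chapter~3 we show that this period is carried by a tempered submodule at each real prime, and that it is non-zero on the cohomological vectors. For the second point we use positivity, as Sun does in \cite{Sun2}. The period is therefore a non-zero cup product, and it stays non-zero after conjugation by $a$. Unfolding the conjugate period gives the theorem (Chapter~4).

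\vspace{2mm}
\noindent\textbf{Caveat.} We use the endoscopic classification for unitary groups in the form stated in \S~1.2. By \cite{AG}, it rests on the twisted weighted fundamental lemma, like the results of Arthur used in \cite{CK}. The multiplicity formula is needed only for generic parameters.

\section{Weakly regular representations and unitary groups}

\subsection{}
Let $F$ be the maximal real subfield of $E$ and $c$ the conjugation. For each $v|\infty$ we fix $E_v\cong\C$. We write $\tilde\pi$ for the dual, $\pi^*=\tilde\pi^c$, and $\pi[s]=\pi\otimes|\det|^s$. Rankin $L$-functions without a superscript are complete. For unitary cuspidal representations they are holomorphic at $1/2$. So the central value for two isobaric sums of such representations is non-zero if and only if it is non-zero for every pair of summands.

Let $\pi\cong\pi^*$ be cuspidal. Exactly one of the functions $L(s,\pi,\As^\pm)$ has a pole at $s=1$. We put $\delta(\pi)=0$ if it is $\As^+$ (the orthogonal case), and $\delta(\pi)=1$ otherwise.

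\begin{defn}
We call $\pi$ \emph{odd} if its parameter at each $v|\infty$ is $\bigoplus_{p\in P_v(\pi)}(z/\bar z)^p$ for a multiset $P_v(\pi)$ of \emph{weights} in $\delta(\pi)/2+\Z$. It is $WRO$ if moreover no weight occurs more than twice in any $P_v(\pi)$.

A \emph{parameter} is an isobaric sum $\Pi$ of pairwise distinct conjugate self-dual cuspidal representations with the same value $\delta(\Pi)$ of $\delta$. It is odd if its summands are.
\end{defn}

Let $t_w(\pi)$ be the Hecke matrix at an unramified prime $w$. For $\pi$ odd and $\delta=\delta(\pi)$, the representation $a(\pi)$ is characterised by
\begin{equation}\label{hecke}
q_w^{\delta/2}\,t_w(a(\pi))=a\big(q_w^{\delta/2}\,t_w(\pi)\big)\quad\text{for almost all }w.
\end{equation}
This is the action of \cite{Cl} on whichever of $\pi$, $\pi[1/2]$ is algebraic. It commutes with duality and with twists by conjugate self-dual characters. We extend it to parameters summand by summand.

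\subsection{}
Let $V$ be a Hermitian space of dimension $N$ over $E$. We use the following results.

\vspace{1mm}
(A) (\cite{Mok}, \cite{CZ}, \cite{Shin}.) A representation $\sigma$ in the discrete spectrum of $\U(V)$ has a standard base change
$$
\boxplus_j\ \big(\pi_j[\tfrac{b_j-1}2]\boxplus\dots\boxplus\pi_j[\tfrac{1-b_j}2]\big).
$$
Here the $\pi_j$ are conjugate self-dual and cuspidal, the pairs $(\pi_j,b_j)$ are distinct, and $\delta(\pi_j)+b_j\equiv N$ mod $2$. Infinitesimal characters correspond. Hecke matrices correspond at every prime where $\sigma$ is unramified, outside a finite set depending only on $V$.

\vspace{1mm}
(B) (\cite{Mok}, \cite{KMSW}.) Let $\Pi=\boxplus\,\Pi_i$ be a parameter of rank $N$ with $\delta(\Pi)\equiv N-1$. If $\sigma$ has base change $\Pi$, each $\sigma_u$ lies in the packet of $\Pi_u$.

For a non-split prime $u$ of $F$, let $A_u(\Pi)$ be the $\Z/2$-vector space whose basis consists of the distinct irreducible summands of the Langlands parameter of $\Pi_u$ that are conjugate self-dual of sign $\delta(\Pi)$. Each $\Pi_i$ defines an element $s_i\in A_u(\Pi)$, the sum of its summands of this kind counted with multiplicity. Its other summands add up to a representation $M\oplus M^*$. The characters $e_u$ of $A_u(\Pi)$ index the members of the packet on all Hermitian spaces of dimension $N$ at $u$. Suppose that $e_u=1$ for almost all $u$ and $\prod_ue_u(s_i)=1$ for all $i$. Then these members are the local factors of a discrete automorphic representation of some $\U(V)$, with base change $\Pi$.

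\begin{lem}\label{support}
Let $\Pi$ be a parameter of rank $N-2r$, $r\ge0$, and let $\chi_1,\dots,\chi_r$ be unitary Hecke characters of $E$ with $\chi_j\ne\chi_j^*$. Consider a cuspidal representation, not necessarily unitary, of a Levi subgroup of $\U(V)$. Assume that the induced representation has, at almost all primes, the base change
\begin{equation}\label{eis}
\Pi\boxplus\chi_1[\tfrac12]\boxplus\chi_1^*[-\tfrac12]\boxplus\dots\boxplus\chi_r[\tfrac12]\boxplus\chi_r^*[-\tfrac12].
\end{equation}
Then the Levi subgroup is $\GL(1)^r\times\U(V_0)$, and the representation of $\U(V_0)$ has base change $\Pi$. In particular, for $r=0$, every automorphic form in the corresponding generalised Hecke eigenspace is cuspidal.
\end{lem}

\begin{proof}
Write the cuspidal datum as $\bigotimes\tau_i\otimes\sigma$. By Jacquet and Shalika \cite{JS}, the summands of (\ref{eis}) are the $\tau_i$, the $\tau_i^*$, and the summands of the base change of $\sigma$. A summand of $\Pi$ cannot be one of the $\tau_i$ or $\tau_i^*$, since it would then occur twice. By (A), no real twist of $\chi_j$ or $\chi_j^*$ occurs in the base change of $\sigma$.
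\end{proof}

\subsection{}
We need the Gan--Gross--Prasad theorems, globally and at the real primes. For a multiset $Y\subset\R$, let $n(Y,p)$ be the number of its elements that exceed $p$.

\vspace{1mm}
(C) (\cite{BPCZ} in codimension one, \cite{BPC} in general.) Let $\Pi$, $\Pi'$ be parameters whose ranks $N_0<N'$ have opposite parity, with $\delta(\Pi)\equiv N_0-1$ and $\delta(\Pi')\equiv N'-1$. Consider pairs $V_0\subset W$ of these dimensions, with $V_0^\perp$ the sum of a line and of hyperbolic planes. Then $L(1/2,\Pi\times\tilde\Pi')\neq0$ if and only if, for some such pair, there are cuspidal representations $\sigma$ of $\U(V_0)$ and $\sigma'$ of $\U(W)$, with base changes $\Pi$ and $\Pi'$, such that the Bessel period is non-zero on $\sigma\otimes\bar\sigma'$. In codimension one this period is the integral over $[\U(V_0)]=\U(V_0)(F)\backslash\U(V_0)(\A_F)$.

\vspace{1mm}
(D) (\cite{SZ}, \cite{BP}, \cite{Xue}.) Fix multisets $P\subset N/2+\Z$ and $Y\subset(N-1)/2+\Z$ with $N+1$ and $N$ elements. Let $W$ run over the Hermitian spaces of dimension $N$ over $\C$, and let $V$ be the sum of $W$ and a positive line. Let $\sigma$, $\sigma'$ run over the tempered packets of $\U(V)$, $\U(W)$ with weights $P$, $Y$. Exactly one of the $\sigma\otimes\bar\sigma'$ has a non-zero continuous $\U(W)$-invariant linear form, and this form is unique up to a scalar. For every pair, integration of smooth matrix coefficients over $\U(W)$ converges absolutely and is continuous. For the distinguished pair it is not identically zero. The character indexing the distinguished $\sigma$ takes the value $\epsilon\,(-1)^{n(Y,p)}$ on $(z/\bar z)^p$. Here $\epsilon=\pm1$ depends on normalisations but not on $p$.

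\subsection{}
Suppose $V$ is not totally definite. At each real prime, write $V_v$ as the orthogonal sum of two definite subspaces of opposite signs. Let $z\in\C^\times$ act trivially on one of them and by $(z/\bar z)^{\pm1}$ on the other. This defines a Shimura datum for $\mathrm{Res}_{F/\Q}\U(V)$, a maximal compact subgroup $K_\infty$, and a decomposition $\gog=\fk\oplus\fp^+\oplus\fp^-$.

Let $S_V$ be a smooth projective toroidal compactification at a neat level, of dimension $d$. A representation $\mathcal E$ of $K_\infty$ gives an automorphic bundle, with extensions $\mathcal E^{\rm can}$ and $\mathcal E^{\rm sub}$ to $S_V$. Let $\mathcal A$ be the space of automorphic forms on $\U(V)$ of the given level.

\vspace{1mm}
(E1) (Su \cite{Su}.) There is a Hecke-equivariant isomorphism
$$
H^i(S_V,\mathcal E^{\rm can})\cong H^i(\fk\oplus\fp^-,K_\infty;\mathcal A\otimes\mathcal E).
$$
It is induced by the inclusion of automorphic forms in the Dolbeault complex of forms having moderate growth together with their derivatives.

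\vspace{1mm}
(E2) (Harris \cite{Ha2}.) Harmonic cusp forms define classes in $H^i(S_V,\mathcal E^{\rm sub})$, and inject into $H^i(S_V,\mathcal E^{\rm can})$. The image of the first group in the second is represented by square-integrable automorphic forms. Serre duality pairs $H^i(S_V,\mathcal E^{\rm can})$ perfectly with $H^{d-i}(S_V,(\mathcal E^\vee\otimes\Omega^d)^{\rm sub})$. On a form of moderate growth and a cusp form, the pairing is given by integration, up to a non-zero constant.

\vspace{1mm}
(E3) (\cite{Mi}, \cite{Ha1}, \cite{BHR}.) The conjugate of $S_V$ by $a\in\Aut(\C)$ is a variety $S_{V^a}$ of the same kind, where $V^a$ and $V$ are identified over the finite ad\`eles. This identification respects Hecke operators, automorphic bundles with their morphisms and their two extensions, and the map $S_W\to S_V$ attached to a compatible hyperplane $W\subset V$. A bundle attached to an irreducible $\mathcal E$ determines the infinitesimal character of the representations contributing to its cohomology. This character consists of one multiset for each embedding $E\to\C$, and conjugation permutes these multisets.

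\vspace{1mm}
Conjugating the eigenvalues of an unramified Hecke algebra of $\U(V)$ amounts to conjugating the matrices $q_w^{(N-1)/2}t_w$ of the base change. This agrees with (\ref{hecke}) when $\delta\equiv N-1$.

\subsection{}
The algebraicity of $WRO$ representations is known \cite{BHR}, \cite{FP}. We also need their conjugates to be cuspidal.

\begin{prop}\label{exist}
If $\pi$ is $WRO$, there is a $WRO$ cuspidal representation $a(\pi)$ satisfying (\ref{hecke}), and $\delta(a(\pi))=\delta(\pi)$.
\end{prop}

\begin{proof}
We use induction on the rank $n$. The case $n=1$ is the theory of algebraic Hecke characters. For $n>1$, twist $\pi$ so that $\delta(\pi)\equiv n-1$. Take all $e_u$ trivial in (B). We obtain a representation $\sigma$ of the quasi-split group, cuspidal by Lemma~\ref{support}. Its real components are generic discrete series or limits of discrete series. They are therefore non-degenerate, and $\sigma$ contributes to coherent cohomology \cite[\S~3]{Ha2}.

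By (E2) and (E3), the conjugate Hecke eigenvalues occur in a discrete representation of $\U(V^a)$. Its infinitesimal character has entries in $(n-1)/2+\Z$, of multiplicity at most $2$. Write its base change as in (A). If $z^\alpha\bar z^\beta$ occurs in $\pi_{j,v}$, then $\alpha,\beta\in(n+b_j)/2+\Z=\delta(\pi_j)/2+\Z$. Since $\pi_{j,v}$ is unitary and generic, $|\alpha+\beta|<1$. Hence $\beta=-\alpha$, and every $\pi_j$ is $WRO$.

If the base change were not cuspidal, all the $\pi_j$ would have rank less than $n$. By induction we could apply $a^{-1}$ to them. This would give an isobaric sum of at least two terms with the Hecke matrices of $\pi$, contrary to \cite{JS}.
\end{proof}

\section{Auxiliary representations}

\subsection{}
The next result produces non-zero central values with prescribed irregular weights.

\begin{prop}\label{aux}
Let $\Pi$, $R$ be odd parameters with $\delta(\Pi)\ne\delta(R)$ and $L(1/2,\Pi\times\tilde R)\neq0$. Let $k\ge\max(2,\mathrm{rank}\,\Pi)$. For each $v|\infty$, let $Y_v$ be a multiset of $3k$ elements of $\delta(R)/2+\Z$, none occurring more than twice, such that
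\begin{equation}\label{parity}
n(Y_v,p)\equiv n(P_v(R),p)\bmod2\qquad\text{for all }p\in P_v(\Pi).
\end{equation}
Then there is a $WRO$ representation $\Sigma$ with weights $Y_v$, which is not a summand of $R$, such that $L(1/2,\Pi\times\tilde\Sigma)\neq0$.
\end{prop}

The proof occupies \S\S~2.2--2.4. After twisting all the data by one conjugate self-dual character, we may assume $\delta(\Pi)\equiv k$.

\subsection{}
We first construct a cusp form on a unitary group of rank $k+1$ over a cubic extension.

Fix a non-trivial character $\psi$ of $\A_E/(E+\A_F)$. At a non-split prime $u$ one has $\varepsilon(1/2,M\oplus M^*,\psi_u)=1$ for every $M$ \cite[\S~5]{GGP}. So
$$
e_u(M)=\varepsilon(1/2,M\otimes\tilde R_u,\psi_u)
$$
defines a character of $A_u(\Pi)$, trivial for almost all $u$. At a split prime the two local root numbers of $\Pi_i\times\tilde R$ cancel. The functional equation and the non-vanishing of $L(1/2,\Pi_i\times\tilde R)$ therefore give
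\begin{equation}\label{sign}
\prod_ue_u(s_i)=\varepsilon(1/2,\Pi_i\times\tilde R)=1
\end{equation}
for each summand $\Pi_i$. For $x\in\frac12+\Z$, the root number of $(z/\bar z)^x$ is the sign of $x$, up to a sign depending only on $\psi_v$. Thus at a real prime $e_v((z/\bar z)^p)=\epsilon_v(-1)^{n(P_v(R),p)}$, with $\epsilon_v$ independent of $p$.

Choose a cyclic cubic extension $F'/F$, split at the finite primes where $e_u\ne1$, and ramified at some prime where $E$ and $\Pi$ are unramified. Then $E'=EF'$ is a CM field. The base changes to $E'$ of the $\Pi_i$ are cuspidal and distinct \cite{AC}. They have the same $\delta$, because their Asai $L$-functions are products of twists of the original ones, and such twists do not vanish at $s=1$ \cite{Sh}.

Fix a finite prime $u_0$ of $F'$, inert in $E'$, lying over a prime where $\Pi$ is unramified and $e_u=1$. Form an odd parameter of rank $k+1$,
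$$
\Pi^\sharp=\Pi_{E'}\boxplus\xi_1\boxplus\xi_2\boxplus\cdots,
$$
where the $\xi_j$ are conjugate self-dual characters whose components at $u_0$ are ramified and pairwise distinct. Such characters exist, since $\U(1)(F'_{u_0})$ is a closed subgroup of the compact group $[\U(1)]$.

List $Y_v$ in decreasing order and distribute its elements cyclically among the three primes $v'|v$. This gives sets $Y_{v'}$ of $k$ \emph{distinct} numbers. Let $(\sigma_{v'},\sigma'_{v'})$ be the pair given by (D) for $P_{v'}(\Pi^\sharp)$ and $Y_{v'}$. The representation $\sigma'_{v'}$ is in the discrete series.

We now choose characters of the groups $A_{u'}(\Pi^\sharp)$. At $v'|\infty$, take the character of $\sigma_{v'}$. For each finite $u$ with $e_u\neq1$, take an extension of $e_u$ at one prime above $u$. At all other primes except $u_0$, take the trivial character. By (D), (\ref{parity}) and (\ref{sign}), the product of these characters on $s_i$ is $\epsilon^{\mathrm{rank}\,\Pi_i}$, for a sign $\epsilon$ independent of $i$. At $u_0$, take the character equal to $\epsilon$ on every unramified basis element. Its value on $s_i$ is also $\epsilon^{\mathrm{rank}\,\Pi_i}$. Its values on the $\xi_{j,u_0}$ are still free, and we choose them so that the product formula holds for the $\xi_j$ too.

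By (B) and Lemma~\ref{support}, there is a cuspidal representation $\sigma$ of a group $G=\U(V)$ over $F'$, with base change $\Pi^\sharp$ and real components $\sigma_{v'}$. By weak approximation, choose a hyperplane $W\subset V$ such that $H=\U(W)$ is, at each $v'$, the subgroup carrying $\sigma'_{v'}$.

\subsection{}
Choose a prime of $F$ that splits completely in $E'$, is unramified for all the data, and avoids the exceptional set of (A) for $W$. Let $w,w'$ be two primes of $F'$ above it, and let $S$ consist of $w$, $w'$ and the real primes. Let $\sigma'_w$ be an unramified tempered representation of $\GL(k,F'_w)$. Let $\sigma'_{w'}$ be a unitary supercuspidal representation of $\GL(k,F'_{w'})$.

Then $\sigma'_S$ is weakly contained in the restriction of $\sigma_S$ to $H(F'_S)$. Indeed, at $w$ and $w'$ the Kirillov model identifies the restriction with the $L^2$ Whittaker space of $\GL(k)$, whose support is the tempered dual \cite[\S~6.3]{SV}. At a real prime, the smooth coefficients of $\sigma_{v'}$ restrict to Harish-Chandra Schwartz functions on $H(F'_{v'})$. Their Plancherel expansion has a non-zero term at the discrete series $\sigma'_{v'}$, by (D).

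Let $\mathcal H\subset L^2([H])$ be the closure of the space of restrictions of smooth forms in $\sigma$. The following is the Burger--Sarnak principle; we recall its proof.

\begin{lem}
The restriction of $\sigma$ to $H(F'_S)$ is weakly contained in $\mathcal H$.
\end{lem}

\begin{proof}
Give $[G]$ and $[H]$ volume one. For a smooth $\varphi\in\sigma$ and $x\in H(F'_S)$, put $\Psi_x(g)=\varphi(gx)\overline{\varphi(g)}$. Choose a split prime $w''\notin S$ at which $\varphi$ is spherical. Let $T$ be a symmetric, bi-spherical probability measure with compact support generating $\SL(k+1,F'_{w''})$, and put $T_j=j^{-1}(T+\dots+T^j)$.

By the mean ergodic theorem and strong approximation, $T_j\Psi_x$ converges in $L^2([G])$ to the projection of $\Psi_x$ on the functions of the determinant. The $T_j\Psi_x$ are uniformly bounded and equicontinuous, so the convergence is also pointwise. Since $\det:[H]\to[\U(1)]$ is onto, we get
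$$
\int_{[H]}T_j\Psi_x\ \longrightarrow\ \int_{[G]}\Psi_x=\langle\sigma(x)\varphi,\varphi\rangle .
$$
As a function of $x$, the left side is a convex combination of diagonal coefficients of $\mathcal H$.
\end{proof}

\subsection{}
Thus $\sigma'_S$ is weakly contained in $\mathcal H$. Consider two conditions on an irreducible unitary representation of $H(F'_S)$:

(i) at $w'$, it is an unramified twist of $\sigma'_{w'}$;

(ii) at $w$, it is unramified, and the eigenvalues of its Hecke matrix have absolute values strictly between $q_w^{-1/2}$ and $q_w^{1/2}$.

\noindent Both conditions are open. The part of $\mathcal H$ satisfying (i) is cuspidal, hence decomposes discretely. So $\sigma'_S$ is a limit of representations $\sigma''_S$ satisfying (i) and (ii), with $\sigma''\subset\mathcal H$ cuspidal. Let $\Sigma_0$ be the base change of such a $\sigma''$. By (ii), all the $b_j$ in (A) equal $1$. By (i) and (B), $\Sigma_0$ is then cuspidal.

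Write the parameter of $\Sigma_{0,v'}$ as $\bigoplus z^{\alpha_i}\bar z^{\beta_i}$. The infinitesimal character is continuous on the unitary dual, so we may take the $\alpha_i$ as close as we wish to the elements $y_i$ of $Y_{v'}$. Conjugate self-duality gives $\beta_i=-\alpha_{j(i)}$ for a permutation $j$. The Luo--Rudnick--Sarnak bound, which holds at all primes \cite{MS}, gives
$$
|\mathrm{Re}(\alpha_i-\alpha_{j(i)})|\le1-\frac2{k^2+1}.
$$
The $y_i$ are distinct and congruent modulo $\Z$. For a close enough approximation we therefore have $j(i)=i$. Then $2\alpha_i=\alpha_i-\beta_i\in\Z$, which forces $\alpha_i=y_i$. So we can choose $\Sigma_0$ with weights exactly $Y_{v'}$.

Since $\sigma''\subset\mathcal H$, the period over $[H]$ is non-zero on $\sigma\otimes\bar\sigma''$. By (C), $L(1/2,\Pi_{E'}\times\tilde\Sigma_0)\neq0$.

Let $\Sigma$ be the automorphic induction of $\Sigma_0$ to $E$ \cite{AC}. It is cuspidal, because the components at $w$ and $w'$ show that $\Sigma_0$ is not Galois invariant. It is conjugate self-dual with weights $Y_v$. For a generator $\gamma$ of $\mathrm{Gal}(E'/E)$ we have, up to finitely many Euler factors,
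$$
L(s,\Sigma,\As^\pm)=L(s,\Sigma_0,\As^\pm)\,L(s,\Sigma_0\times\Sigma_0^{\gamma c}).
$$
The last factor does not vanish at $s=1$. Hence $\delta(\Sigma)=\delta(\Sigma_0)\equiv k-1\equiv\delta(R)$, and $\Sigma$ is $WRO$. It is ramified below $w'$, so it is not a summand of $R$. Finally $L(s,\Pi\times\tilde\Sigma)=L(s,\Pi_{E'}\times\tilde\Sigma_0)$. This proves Proposition~\ref{aux}.

\subsection{}
We now reduce to one standard arrangement of weights. Given integers $h>r\ge1$ and $b$, define integers
$$
x_1\ge u_1>x_2\ge u_2>\dots>x_h\ge u_h>x_{h+1}
$$
by $u_{r+1}=b$ and
\begin{equation}\label{pattern}
x_{i+1}=u_i-1,\qquad x_i=u_i+1\ \ (i\le r),\qquad x_i=u_i\ \ (r<i\le h).
\end{equation}
We shall use three multisets:
$$
P=\{x_i\}\sqcup\{u_i\},\qquad P^0=\{x_i\}_{i>r}\sqcup\{u_i\}_{i>r},\qquad P'=\{u_i-\tfrac12\}\sqcup\{u_i-\tfrac12\}.
$$
With $\ell=h-r$, the multiset $P^0$ contains each of $b,b-1,\dots,b-\ell+1$ twice, and $b-\ell$ once. Since $u_{i-1}=u_i+2$ for $2\le i\le r$, we have
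\begin{equation}\label{gap}
u_i+\tfrac12\notin P'\qquad(i\le r).
\end{equation}

\begin{prop}\label{complete}
Let $\pi$, $\rho$ be $WRO$, with $\delta(\pi)=0$, $\delta(\rho)=1$ and $L(1/2,\pi\times\tilde\rho)\neq0$. There exist $h,r,b$ and $WRO$ representations $\pi_1$, $\rho_1$ such that $\Pi=\pi\boxplus\pi_1$ and $\Pi'=\rho\boxplus\rho_1$ are parameters, with weights $P^0$ and $P'$ at every real prime, and
$$
L(1/2,\Pi\times\tilde\Pi')\neq0 .
$$
\end{prop}

\begin{proof}
Let $n$, $m$ be the ranks of $\pi$, $\rho$. Choose $b$ and $\ell$ so that $[b-\ell+1,b]$ contains every weight of $\pi$, and contains $y+\frac12$ for every weight $y$ of $\rho$. Increase $\ell$ until $2\ell+1-n=3k_1$ with $k_1\geq\max(2,m)$. For each weight $y$ of $\rho$, the number $n(P^0,y)$ is even. So Proposition~\ref{aux} applies to the pair $(\rho,\pi)$, with $Y_v$ the complement of $P_v(\pi)$ in $P^0$. It gives $\pi_1$, and $L(1/2,\Pi\times\tilde\rho)\neq0$ by the functional equation.

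Next choose $h>\ell$ with $2h-m=3k_2$ and $k_2\geq2\ell+1$, and put $r=h-\ell$. All the numbers $n(P',p)$ are even. So Proposition~\ref{aux} applies to $(\Pi,\rho)$, with $Y_v$ the complement of $P_v(\rho)$ in $P'$. It gives $\rho_1$.
\end{proof}

\section{The real primes}

\subsection{}
In this chapter $G=\U(h+1,h)$ is the group of a Hermitian space with an orthogonal basis $e_1,\dots,e_{2h+1}$ of signs $+,-,\dots,-,+$. Let $H=\U(h,h)$ be the stabiliser of $e_1$. Let $K$, $K'$ be the maximal compact subgroups defined by this basis, and $\fb\subset\gog$ the upper triangular Borel subalgebra. All simple roots of $\fb$ and of $\fb\cap\fh$ are non-compact. These two chambers and the Harish-Chandra parameters
$$
\lambda=(x_1,u_1,\dots,x_h,u_h,x_{h+1}),\qquad
\lambda'=(u_1-\tfrac12,u_1-\tfrac12,\dots,u_h-\tfrac12,u_h-\tfrac12)
$$
therefore define non-zero limits of discrete series $D$ of $G$ and $D'$ of $H$. Their weights are $P$ and $P'$.

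Let $\varrho_n$, $\varrho_c$ be the half-sums of the positive non-compact and compact roots. The difference $\varrho_n-\varrho_c$ is $0$ for $G$, and $(\frac12,-\frac12,\dots,\frac12,-\frac12)$ for $H$. So the lowest $K$-type $\mu$ of $D$ has highest weight $\lambda$. By (\ref{pattern}), the lowest $K'$-type $\mu'$ of $D'$ has highest weight $(u_1,x_2,\dots,u_h,x_{h+1})$. This is the restriction of $\lambda$ to the torus of $H$.

\subsection{}
Let $\fp^-$ be spanned by the root vectors for $\varepsilon_i-\varepsilon_j$ with $i$ even and $j$ odd, and put $\fp'^-=\fp^-\cap\fh$. The space $\fu=\fb\cap\fp^-$ has dimension $q=h(h+1)/2$. It lies in $\fp'^-$, since none of its roots involves $\varepsilon_1$. Let $\gamma$ be the sum of its roots, and put $\nu=\lambda-\gamma$. The odd coordinates of $\nu$ are $x_i+i-1$ and the even ones are $u_i+i-h-1$, so $\nu$ is dominant for $K$.

Let $U$ be the irreducible $K$-module with highest weight $\nu$. Let $U'\subset U$ be the $K'$-module generated by a highest weight vector $v_\nu$. A generator $\omega$ of $\Lambda^q\fu$ is a highest weight vector, because $\fb\cap\fk$ normalises $\fu$. Hence $\omega\otimes v_\nu$ generates a copy of $\mu$ under $K$, and a copy of $\mu'$ under $K'$. The orthogonal projections on these copies define cochains
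$$
\kappa:\Lambda^q\fp^-\otimes U\to\mu\subset D,\qquad
\kappa':\Lambda^q\fp'^-\otimes U'\to\mu'\subset D'.
$$

They are harmonic cocycles for the $(\fk\oplus\fp^-,K)$-cohomology of $D\otimes U^\vee$ and its analogue for $H$. To see this, recall that on an irreducible unitary module the Laplacian is a scalar (the Okamoto--Ozeki formula; see \cite{Ha2}). The scalar is zero if the infinitesimal character is $\nu+\varrho_c+\varrho(\fp^-)$. Since $\varrho(\fp^-)=\gamma-\varrho_n$, this character is $\lambda$ for $G$ and $\lambda'$ for $H$.

Let $y$ run over an orthonormal basis of $\Lambda^q\fp'^-\otimes U'$, and put
\begin{equation}\label{xi}
\zeta=\sum_y\kappa(y)\otimes\overline{\kappa'(y)}\ \in\ \mu\otimes\bar\mu'.
\end{equation}
This vector is $K'$-invariant. It is non-zero, because $\kappa$ and $\kappa'$ are injective on the $K'$-span of $\omega\otimes v_\nu$, and $\kappa'$ kills the orthogonal complement of that span.

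\begin{lem}\label{positive}
Let $\sigma$, $\sigma'$ be members of the tempered packets of $G$, $H$ with weights $P$, $P'$. Let $l$ be a non-zero continuous $H$-invariant form on $\sigma\otimes\bar\sigma'$. Then $\sigma=D$, $\sigma'=D'$ and $l(\zeta)\neq0$.
\end{lem}

\begin{proof}
We use Sun's positivity theorem \cite{Sun1}. It concerns an irreducible unitary representation with real infinitesimal character, and a non-zero vector in a lowest $K$-type. It says that the diagonal coefficient of this vector is positive on the non-compact factor $\exp\fp_\R$ of the Cartan decomposition.

Apply it to the representation $D\otimes\bar D'$ of $G\times H$ and to $\zeta$. Since $\zeta$ is $K'$-invariant, $\langle x\zeta,\zeta\rangle>0$ for all $x$ in the diagonal subgroup $H$. Thus $z\mapsto\int_H\langle xz,\zeta\rangle\,dx$ is a continuous invariant form on $D\otimes\bar D'$, and it is positive on $\zeta$. The uniqueness assertions in (D) finish the proof.
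\end{proof}

\subsection{}
Put $a_i=u_i+\frac12$ for $i\le r$. Let $J$ be the Harish-Chandra module of the principal series of $G$ induced from the character of $(\C^\times)^h\times\U(1)$ with components
$$
(z/\bar z)^{a_i}(z\bar z)^{1/2}\ \ (i\le r),\qquad(z/\bar z)^{u_i}\ \ (r<i\le h),\qquad z^{x_{h+1}} .
$$
It is not tempered, and its infinitesimal character is $P$. Let $Z(\fh)$ be the centre of the enveloping algebra of $\fh$.

\begin{lem}\label{socle}
There are a submodule $J_0\subset J$ and an element $C\in Z(\fh)$ such that:

(i) $J_0$ is a direct sum of members of the tempered packet with weights $P$;

(ii) $CJ\subset J_0$;

(iii) the infinitesimal character $P'$ does not vanish on $C$.
\end{lem}

\begin{proof}
Consider the $\theta$-stable parabolic subalgebra containing $\fb$ with Levi subgroup $\U(1,1)^h\times\U(1)$. Since $u_i>x_{i+1}$, the parameter $\lambda$ is in the good range for it. In this range cohomological induction $\mathcal L$ is exact and preserves irreducibility. It takes standard modules to standard modules, and discrete series and their limits to representations of the same kind \cite[Ch.~VIII and \S\S~XI.8--10]{KV}. Hence
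$$
J\cong\mathcal L(J_1\otimes\dots\otimes J_h\otimes\xi),
$$
where $\xi$ is a character of $\U(1)$ and the $J_i$ are principal series of $\U(1,1)$. For $i>r$, $J_i$ is the sum of two limits of discrete series. For $i\le r$, it contains the sum of two discrete series, with one-dimensional quotient. Let $J_0$ be obtained by replacing $J_1,\dots,J_r$ by these submodules. This gives (i). Every composition factor $X$ of $J/J_0$ is cohomologically induced from a module that is one-dimensional in some block $j\le r$.

Let $C_j\in Z(\fh)$ be the element whose value at the infinitesimal character $(y_1,\dots,y_{2h})$ is $\prod_k(y_k-a_j)$. We claim that $C_j$ kills $X$.

Consider the generalised Verma modules $M_t$ induced from characters of a parabolic subalgebra whose Levi factor is the product of the $j$-th block $\mathfrak{gl}(2)$ and a torus. We fix the infinitesimal character to be $(a_j+\frac12,a_j-\frac12)$ in that block, and let its other coordinates $t\in\C^{2h-1}$ vary. For a suitable $t$, the annihilator of $X$ contains that of $M_t$. This follows from three facts. Derived Bernstein functors enlarge annihilators. The annihilator of an induced module increases with that of the inducing module. A Verma module for $\mathfrak{gl}(2)$ has the smallest annihilator among modules with its infinitesimal character. (See \cite{KV} and \cite[5.1.7, 8.4.3]{Di}.) So it suffices to show that $C_j$ kills every $M_t$.

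If $t$ is dominant, regular and integral, $M_t$ has a finite-dimensional irreducible quotient. By the branching rule, the infinitesimal character of each $\fh$-constituent of this quotient strictly interlaces that of $M_t$. It therefore contains $a_j$, and $C_j$ kills the quotient. Now identify all the $M_t$ with the enveloping algebra of the opposite nilradical. For a fixed vector $y$, the vector $C_jy$ depends polynomially on $t$ and stays in a fixed finite-dimensional subspace. That subspace injects into the finite-dimensional quotient when $t$ is far enough from the walls. Such $t$ are Zariski dense, so $C_jy=0$ for all $t$. The claim follows.

Take $C=(C_1\cdots C_r)^e$, where $e$ is the length of $J$. Then (ii) holds by the claim, and (iii) by (\ref{gap}).
\end{proof}

\section{Rankin $L$-functions}

\subsection{}
Let $V$ be a Hermitian space over $E$ of dimension $2h+1$, equal to the sum of a subspace $V_0$ and $r$ hyperbolic planes. Let $W\subset V$ be a non-degenerate hyperplane. By Witt's theorem, $W$ is isomorphic to the sum of $V_0$, a line and $r-1$ hyperbolic planes. Conversely, every pair $V_0\subset W$ as in (C), of dimensions $2(h-r)+1$ and $2h$, arises in this way.

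Let $\sigma$, $\sigma'$ be cuspidal representations of $\U(V_0)$, $\U(W)$ whose base changes $\Pi$, $\Pi'$ are parameters. Let $\chi_1,\dots,\chi_r$ be distinct unitary Hecke characters, and put $\tau=\chi_1\boxplus\dots\boxplus\chi_r$. For $\mathbf s\in\C^r$ we have the induced representation
$$
I(\mathbf s)=\mathrm{ind}\big(\chi_1[s_1]\otimes\dots\otimes\chi_r[s_r]\otimes\sigma\big)
$$
of $\U(V)(\A_F)$, its Eisenstein series $\mathrm{Eis}(f,\mathbf s)$, and the meromorphic functions
$$
Z(f,\varphi',\mathbf s)=\int_{[\U(W)]}\mathrm{Eis}(f,\mathbf s)(x)\,\overline{\varphi'(x)}\,dx\qquad(\varphi'\in\sigma').
$$
On the line $\mathbf s=(s,\dots,s)$ these integrals have been unfolded, with the following result (\cite[\S~4 and Appendix~A]{JZ}; see also \cite[\S~8]{BPC}).

\vspace{1mm}
(F) If the Bessel period vanishes on $\sigma\otimes\bar\sigma'$, then $Z$ vanishes on this line. Otherwise, for factorisable data and $S$ large, $Z$ is the product of a non-zero constant, of local integrals at the primes of $S$, and of
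\begin{equation}\label{euler}
\frac{L^S(s+\frac12,\tau\times\tilde\Pi')}{L^S(s+1,\tau\times\tilde\Pi)\,L^S(2s+1,\tau,\As^-)} .
\end{equation}
The data at $S$ can be chosen so that the local integrals do not vanish at a prescribed point.

\vspace{1mm}
We may apply the first assertion to the characters $\chi_j[it_j]$, for generic real $t_j$. By analytic continuation, the vanishing of the Bessel period then implies that $Z$ vanishes on all of $\C^r$.

\subsection{}
Suppose $W$ and $V$ carry compatible Shimura data, and let $d=\dim S_W$. Choose the compactifications so that there is a map $S_W\to S_V$. Given an equivariant map $\mathcal E\to\mathcal E'$ of coefficient modules, restriction and Serre duality give a pairing
\begin{equation}\label{cup}
H^i(S_V,\mathcal E^{\rm can})\times H^{d-i}(S_W,(\mathcal E'^\vee\otimes\Omega^d)^{\rm sub})\longrightarrow\C .
\end{equation}

\begin{defn}
Let $\Pi$, $\Pi'$ be parameters of ranks $2(h-r)+1$ and $2h$, with $\delta(\Pi)=0$ and $\delta(\Pi')=1$. We call them \emph{linked} if some pairing (\ref{cup}) is non-zero on two Hecke eigenclasses $\alpha$, $\beta$ of the following kind. At almost all primes, $\beta$ has the eigenvalues of $\tilde\Pi'$, and $\alpha$ has those of (\ref{eis}). Here the $\chi_j$ are unitary, $\chi_j\neq\chi_j^*$, and each $\chi_j[\frac12]$ is an algebraic Hecke character.
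\end{defn}

\begin{prop}\label{forward}
The parameters $\Pi$, $\Pi'$ of Proposition~\ref{complete} are linked.
\end{prop}

\begin{proof}
By (C) there are $V_0\subset W$ and $\sigma$, $\sigma'$ with a non-zero Bessel period. Form $V$ as in \S~4.1. For $j\le r$, choose a unitary character $\chi_j$ equal to $(z/\bar z)^{a_j}$ at all Archimedean primes, with $\chi_j\ne\chi_j^*$. One can take a conjugate symplectic character of this infinity type and multiply it by a suitable character of finite order. Since the $a_j$ are distinct, $\chi_i\ne\chi_j,\chi_j^*$ for $i\neq j$.

The Eisenstein series is holomorphic at $\mathbf s_0=(\frac12,\dots,\frac12)$. Indeed, a global intertwining operator of rank one is holomorphic on the unitary axis, and has a pole to the right of it only if the reflection fixes the unitary cuspidal datum \cite[IV.1.11, IV.3.12]{MW}. Our choice of characters excludes this, so all constant terms are holomorphic at $\mathbf s_0$.

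The quotient (\ref{euler}) is finite and non-zero at $s=1/2$. Its denominator converges absolutely there. Its numerator is a product of values at $1$ with no pole, and these are non-zero by \cite{Sh}. By (F), $Z(\cdot,\cdot,\mathbf s_0)$ is a non-zero $\U(W)(\A_F)$-invariant form on $I(\mathbf s_0)\otimes\bar\sigma'$. It is continuous in the Archimedean variables, since Eisenstein series have uniform moderate growth and cusp forms decrease rapidly. In particular it is non-zero on vectors that are finite under the maximal compact subgroups.

Let $v$ be a real prime. All weights in $P'$, and all but one in $P^0$, are double. So the parameters of $\sigma'_v$ and $\sigma_v$ come from Borel subgroups. The two groups are therefore quasi-split, and $\sigma_v$ is a summand of a unitary principal series. After changing the sign of the form at $v$ if necessary, $\U(V_v)\supset\U(W_v)$ is the pair $G\supset H$ of Chapter~3, and $I(\mathbf s_0)_v$ is a summand of $J$.

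Applying the element $C$ of Lemma~\ref{socle} to $f$ at $v$ multiplies $Z(f,\varphi',\mathbf s_0)$ by a non-zero scalar. Hence $Z$ remains non-zero when each $I(\mathbf s_0)_v$ is replaced by a suitable irreducible summand of $I(\mathbf s_0)_v\cap J_0$. By Lemma~\ref{positive}, this summand is $D$ and $\sigma'_v=D'$. Choose finite components $f_{\rm fin}$, $\varphi'_{\rm fin}$ for which the resulting Archimedean form is non-zero. By multiplicity one it is a product of local forms. Lemma~\ref{positive} now gives
\begin{equation}\label{nonzero}
Z\Big(\bigotimes_{v|\infty}\zeta\ \otimes f_{\rm fin}\otimes\bar\varphi'_{\rm fin},\ \mathbf s_0\Big)\neq0 .
\end{equation}

Take the Shimura data that act trivially on the odd basis vectors at each $v$ and give the space $\fp^-$ of \S~3.2. Put $\mathcal E=\bigotimes_vU^\vee$, $\mathcal E'=\bigotimes_vU'^\vee$ and $i=q\,[F:\Q]$. Because $D$ is a submodule of $I(\mathbf s_0)_v$, the Eisenstein series of $\bigotimes\kappa\otimes f_{\rm fin}$ is a cocycle. By (E1) it defines a class $\alpha\in H^i(S_V,\mathcal E^{\rm can})$. The cochain $\bigotimes\kappa'\otimes\varphi'_{\rm fin}$ is a harmonic cusp form. Its image under the conjugate-linear Hodge star defines a class $\beta$ in the second group of (\ref{cup}). By (E2) and (\ref{xi}), the pairing of $\alpha$ and $\beta$ is a non-zero multiple of (\ref{nonzero}).
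\end{proof}

\subsection{}
The converse needs no information at the real primes.

\begin{prop}\label{back}
If $\Pi$ and $\Pi'$ are linked, then $L(1/2,\Pi\times\tilde\Pi')\neq0$.
\end{prop}

\begin{proof}
By (E1) and Lemma~\ref{support}, the generalised eigenspace of $H^i(S_W,\mathcal E'^{\rm can})$ attached to $\Pi'$ consists of classes of harmonic cusp forms. Their images under the Hodge star pair perfectly with them. By Serre duality these images fill the dual eigenspace. So $\beta$ is represented by a cusp form.

By (E1), $\alpha$ is represented by a cocycle with values in automorphic forms. We may project it to the generalised Hecke eigenspace attached to (\ref{eis}). By (E2), the pairing of $\alpha$ and $\beta$ is a finite sum of periods. Hence
$$
\int_{[\U(W)]}\phi\,\bar\varphi'\neq0
$$
for some $\phi$ in that eigenspace, and some $\varphi'$ in a cuspidal representation $\sigma'$ with base change $\Pi'$.

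By Franke's theorem \cite{Fr}, $\phi$ is a finite sum of Taylor coefficients of cuspidal Eisenstein series, each first multiplied by a polynomial that removes its singularities. Only cuspidal data with the Hecke matrices (\ref{eis}) are needed. By Lemma~\ref{support}, these series are of the type considered in \S~4.1, for cuspidal representations $\sigma$ with base change $\Pi$. Taking Taylor coefficients commutes with integration against $\bar\varphi'$. So one of the functions $Z(f,\varphi',\mathbf s)$ is not identically zero. By \S~4.1 the Bessel period is non-zero on $\sigma\otimes\bar\sigma'$, and (C) gives the result.
\end{proof}

\subsection{}
We can now prove the main result.

\begin{thm}\label{main}
Let $E$ be a CM field. Let $\pi$, $\rho$ be $WRO$ cuspidal representations of $\GL(n,\A_E)$ and $\GL(m,\A_E)$, with $\delta(\pi)\neq\delta(\rho)$. For every $a\in\Aut(\C)$,
$$
L(1/2,\pi\times\rho)=0\ \Leftrightarrow\ L(1/2,a(\pi)\times a(\rho))=0 .
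$$
\end{thm}

\begin{proof}
We may assume $\delta(\pi)=0$, and replace $\rho$ by its dual. Suppose $L(1/2,\pi\times\tilde\rho)\neq0$. Let $\Pi=\pi\boxplus\pi_1$ and $\Pi'=\rho\boxplus\rho_1$ be given by Proposition~\ref{complete}. By Proposition~\ref{forward} they are linked, by classes $\alpha$, $\beta$ and characters $\chi_j$. By Proposition~\ref{exist}, $a(\Pi)$ and $a(\Pi')$ exist and are parameters with the same $\delta$.

Define $\chi'_j$ by $\chi'_j[\frac12]=a(\chi_j[\frac12])$. It is unitary, since conjugation preserves the weight of an algebraic Hecke character. Moreover $\chi'_j\chi_j'^c=a(\chi_j\chi_j^c)\neq1$.

The pairing (\ref{cup}) is defined by algebraic geometry, so it commutes with base change by $a$. By (E3), the conjugates of $\alpha$ and $\beta$ are classes on $S_{V^a}$ and $S_{W^a}$ with non-zero pairing. Their Hecke eigenvalues are those attached to $a(\Pi)$, the $\chi_j'$ and $a(\Pi')$. Thus $a(\Pi)$ and $a(\Pi')$ are linked. Proposition~\ref{back} gives $L(1/2,a(\Pi)\times a(\tilde\Pi'))\neq0$. Hence its factor $L(1/2,a(\pi)\times a(\tilde\rho))$ is non-zero.

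For the converse, apply the same argument to the $WRO$ representations $a(\pi)$, $a(\rho)$ and to $a^{-1}$.
\end{proof}

\noindent\textbf{Corollary.} \textit{Let $\pi$, $\rho$ be regular algebraic, self-dual, cuspidal representations over a totally real field $F$, of even and odd rank respectively. Let $E/F$ be a CM quadratic extension, with character $\eta$, over which both remain cuspidal. Then the vanishing of
$$
L(1/2,a(\pi)\times a(\rho))\;L(1/2,a(\pi)\times a(\rho)\otimes\eta)
$$
does not depend on $a\in\Aut(\C)$.}

\vspace{2mm}
Indeed, $\pi$ is symplectic and $\rho$ is orthogonal \cite[Proposition~1.1]{CK}. Their base changes $\pi_E$, $\rho_E$ are therefore $WRO$, with $\delta=1$ and $\delta=0$. The displayed product is $L(1/2,a(\pi_E)\times a(\rho_E))$.

\end{document}
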